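\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\adj}{adj}

\title{Closed analytic surfaces with the same Minkowski data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Motivated by Yau's nonconvex Minkowski problem, we study area-preserving Combescure transformations of closed surfaces. In every genus, we construct two non-congruent embedded real-analytic surfaces in $\R^3$ with the same Gauss map and the same Gaussian curvature. The Gauss map has only fold singularities. Thus the curvature, viewed as a multivalued function of the normal, does not determine a closed surface, even an analytic one with nondegenerate parabolic curves. This also answers a question of Klassen and Michor in shape analysis. The examples come from embedded analytic surfaces of arbitrary genus having a nontrivial infinitesimal bending, which we build from spheres and an explicit algebraic neck.
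\end{abstract}

\maketitle

\section{Introduction}

Our starting point is Minkowski's theorem: a closed surface of positive Gaussian curvature $K$ is determined up to translation by $K$ as a function of the outer normal $N$ \cite{Min}. On a nonconvex surface, the same normal occurs at several points, and one gets a multivalued function
\[
 n\longmapsto \{K(x): N(x)=n\},\qquad n\in S^2,
\]
which we call the \emph{Minkowski data}. In his 1993 list of problems, Yau \cite{Yau} proposed this extension of the Minkowski problem. In paraphrase, he asked whether the data determine a closed surface that is real-analytic, or smooth and suitably nondegenerate at the points with $K=0$.

The same issue arises in shape analysis, where a parametrized surface is encoded by its normal and its area element (the \emph{square root normal field}). Klassen and Michor \cite{KM} found different closed surfaces with the same field by sliding bumps along a planar region. They asked whether there are closed examples without flat places \cite[\S3.4]{KM}. We settle both questions.

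Our approach comes from the work of Pirahmad, Pottmann, and Skopenkov \cite{PPS} on \emph{area-preserving Combescure transformations} of nets. Such transformations keep the normal and the area element, hence the Minkowski data. A key observation in \cite[\S2.2.2]{PPS} is that area is a quadratic form on the linear space of parallel nets, and a net $f$ is orthogonal to its Christoffel dual $f^*$. If the two have equal areas, then all the nets $f\cosh t+f^*\sinh t$ do. For smooth nets, equality of the areas forces $f$ to be translational \cite[\S4.1]{PPS}. A closed translational surface $a(u)+b(v)$ has zero signed volume, so it is never embedded.

We therefore keep the orthogonality and drop the equality of areas. The area element of $f+tf^*$ is then no longer constant in $t$, but it is still \emph{even}. So $f+tf^*$ and $f-tf^*$ have the same Minkowski data. On a closed surface, the role of $f^*$ is played by the rotation field of an infinitesimal bending.

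The main difficulty is to find closed \emph{analytic} surfaces of given genus that have such a bending. The bending equation is of mixed type, cutoff functions are unavailable, and in genus at least $2$ there is no rotational symmetry to separate the variables. We treat the surface and its bending together as the unknown. The equation becomes underdetermined, and its solutions can be glued and then made analytic.

\subsection{Pointers to the literature}
The Minkowski problem has been extended to polyhedral herissons by V.~Alexandrov \cite{Ale} and to hedgehogs by Martinez-Maure \cite{MM}. Hedgehogs are fronts, in general singular, that are parametrized by their normals. Uniqueness fails for smooth non-analytic ones \cite{MM}.

Closed surfaces with nontrivial infinitesimal bendings go back to Cohn-Vossen \cite{CV}, as does the passage from a bending $\tau$ to the isometric surfaces $f\pm t\tau$. Analytic examples are due to Rembs \cite{Rem} and Trotsenko \cite{Tro}, among others. They can already be inserted into identity~\eqref{eq-even} below to get analytic spheres with equal Minkowski data, although we have not seen this consequence recorded. All the embedded analytic examples known to us are surfaces of revolution or projective images of such. This excludes genus at least $2$, and the Gauss map of a torus of revolution is never finite-to-one. Very recently, Ghomi, Qiu, Raffaelli, and Zhang \cite{GQRZ} found smooth nonrigid tight surfaces of every positive genus. Their bendings vanish on open sets and thus are not analytic.

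Several of our tools are borrowed. The projective invariance of bendings is due to Darboux and Sauer; see \cite{Izm}. Inverting an underdetermined operator by a differential operator is the method of Nash and Gromov \cite[\S2.3]{Gro}. Our analytic approximation combines Moser's iteration \cite{Mos} with the division by a degenerate Jacobian in Tougeron's implicit function theorem \cite{Tou}. Joining spheres by small necks is familiar from Kapouleas' surfaces of constant mean curvature \cite{Kap}.

\subsection{Contributions and overview}
In Section~\ref{sec-pairs}, we state the main result, Theorem~\ref{th-main}: \emph{uniqueness fails for embedded analytic surfaces of every genus}. We reduce it to finding a suitable nonrigid surface.

In Section~\ref{sec-glue}, we show how to glue surfaces together with their bendings, and how to approximate the result by analytic ones.

In Section~\ref{sec-genus}, we construct nonrigid embedded analytic surfaces of every genus. See Theorem~\ref{th-bending}. The building block is the quartic $(x^2+y^2)^2=1+z^2$, which has an explicit bending decaying at both ends.

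In Section~\ref{sec-smooth}, we turn to smooth surfaces and deduce from \cite{GQRZ} that the same data can belong to a continuum of tight surfaces. Section~\ref{sec-final} lists what remains open.

\section{Minkowski pairs}\label{sec-pairs}

We state the main theorem in Section~\ref{ssec-statement}, collect basic facts on bendings in Section~\ref{ssec-geometry}, and give the reduction in Section~\ref{ssec-reduction}.

\subsection{Statement of the main theorem}\label{ssec-statement}
Surfaces are connected and oriented, maps are $C^\infty$, and \emph{analytic} means real-analytic. Unless stated otherwise, closeness refers to the $C^\infty$ topology. The \emph{vector area} of an immersion $f\colon M\to\R^3$ is the $2$-form
\[
 \omega_f=f_u\times f_v\,du\wedge dv=N\,dA .
\]
Closed embedded surfaces are oriented by the outer normal.

\begin{definition}
Two immersions $f^+,f^-\colon M\to\R^3$ form a \emph{Minkowski pair} if $\omega_{f^+}=\omega_{f^-}$.
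\end{definition}

Equivalently, they have the same square root normal field. Since $N_u\times N_v=Kf_u\times f_v$, they share both $N$ and $K$, hence the Minkowski data with multiplicities. We have $df^-=df^+\circ B$ with $\det B=1$. Where $B$ has distinct real eigenvalues, its eigendirections form a common conjugate net, and we get an area-preserving Combescure transformation in the sense of \cite{PPS}.

We say that $N$ \emph{has only folds} if at each point with $K=0$ the kernel of $dN$ is a line and the derivative of $K$ along it is nonzero. In this case, $0$ is a regular value of $K$, and $N$ is locally at most two-to-one. On a closed surface, the Minkowski data are then finite sets.

\begin{theorem}\label{th-main}
For each $g\ge0$, there is a Minkowski pair of analytic embeddings $f^+,f^-$ of a closed surface $M$ of genus $g$ such that no isometry of $\R^3$ takes $f^+(M)$ to $f^-(M)$. Their common Gauss map has only folds.
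\end{theorem}

\subsection{Geometric properties}\label{ssec-geometry}
For $F=(f,\tau)\colon M\to\R^3\times\R^3$, consider the symmetric tensor
\[
 \D(F)=df\cdot d\tau .
\]
If $f$ is an immersion and $\D(F)=0$, then $\tau$ is an (infinitesimal) \emph{bending} of $f$, and we call $F$ a \emph{bending pair}. In this case, the map $f_u\mapsto\tau_u$, $f_v\mapsto\tau_v$ extends uniquely to a skew-symmetric operator. So there is a unique \emph{rotation field} $r$ with $d\tau=r\times df$. It is analytic if $F$ is. The bending is \emph{trivial} if $r$ is constant.

\begin{proposition}\label{p-even}
For a bending pair, $r_u$ and $r_v$ are tangent to $f$, and
\begin{equation}\label{eq-even}
 \omega_{f+tr}=\omega_f+t^2\,r_u\times r_v\,du\wedge dv=\omega_{f-tr}\qquad\text{for all }t\in\R .
\end{equation}
\end{proposition}

\begin{proof}
The identity $\tau_{uv}=\tau_{vu}$ reads $f_u\times r_v+r_u\times f_v=0$, that is, the mixed area of $f$ and $r$ vanishes. This gives~\eqref{eq-even}. Scalar multiplication by $f_u$ and $f_v$ gives $r_u\cdot N=r_v\cdot N=0$.
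\end{proof}

Bending pairs can be moved by projective maps. We need two cases.

\begin{lemma}[Darboux--Sauer]\label{l-projective}
Let $A\in GL_3(\R)$ and $e\in\R^3$. If $(f,\tau)$ is a bending pair, then so are
\[
 (Af,\ A^{-T}\tau)\qquad\text{and, where }1+e\cdot f\ne0,\qquad
 \Big(\frac{f}{1+e\cdot f},\ \frac{\tau+(\tau\cdot f)e}{1+e\cdot f}\Big).
\]
The second transformation is inverted by changing the sign of $e$.
\end{lemma}

\begin{proof}
The first case is clear. For the second, the $\R^4$-valued maps $X=(f,1+e\cdot f)$ and $Y=(\tau+(\tau\cdot f)e,-\tau\cdot f)$ satisfy $X\cdot Y=0$ and $dX\cdot dY=df\cdot d\tau=0$. These two equations survive division of $X$ and $Y$ by $1+e\cdot f$, which makes the last coordinate of $X$ constant. The inverse is checked by substitution.
\end{proof}

We call these the \emph{images} of the pair under the maps $x\mapsto Ax$ and $x\mapsto x/(1+e\cdot x)$. In the next two classical examples, $\R^3=\C\times\R$.

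\begin{example}[Surfaces of revolution \cite{CV}]\label{ex-revolution}
Let $f=(\rho(z)e^{i\varphi},z)$, let $k\ge2$ be an integer, and put
\begin{equation}\label{eq-mode}
 \tau=\Big(\psi\,(-k\cos k\varphi+i\sin k\varphi)e^{i\varphi},\ \frac{\rho\psi'+(k^2-1)\rho'\psi}{k}\cos k\varphi\Big),\qquad\psi=\psi(z).
\end{equation}
Then $f_\varphi\cdot\tau_\varphi=f_z\cdot\tau_\varphi+f_\varphi\cdot\tau_z=0$, while $f_z\cdot\tau_z$ vanishes if and only if
\begin{equation}\label{eq-ode}
 \rho\psi''+(k^2-1)\rho''\psi=0 .
\end{equation}
\end{example}

\begin{example}[The paraboloid]\label{ex-paraboloid}
Let $f=(w,|w|^2)$. For each holomorphic $h(w)$, differentiation shows that
\[
 \tau[h]=(2h-2w\Re h',\ \Re h')
\]
is a bending. Each bending near $w=0$ has this form. Indeed, eliminating the horizontal components from $\D=0$ shows that the vertical one is harmonic, hence equals some $\Re h'$. The difference from $\tau[h]$ is then a planar Killing field $a+ibw=\tau[(a+ibw)/2]$, where $b\in\R$.

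The fields $\tau[aw^n]$ with $n=0,1,2$ are trivial. For $n\ge3$, they are obtained from~\eqref{eq-mode} with $\rho=\sqrt z$, $k=n-1$, $\psi=2|a|z^{n/2}$ by a rotation about the axis. The field
\[
 \tau_\infty=\tau[-w^{-3}/2]
\]
is~\eqref{eq-mode} with $k=4$ and $\psi=z^{-3/2}$.
\end{example}

\subsection{Reduction to bending pairs}\label{ssec-reduction}

\begin{proposition}\label{p-reduction}
Let $(f,\tau)$ be an analytic bending pair on a closed surface $M$ such that
\begin{enumerate}
\item[\textup{(i)}] $f$ is an embedding and $\tau$ is nontrivial;
\item[\textup{(ii)}] the identity is the only isometry of $\R^3$ preserving $f(M)$;
\item[\textup{(iii)}] only finitely many orthogonal maps preserve the set $\Gamma$ of critical values of $N$.
\end{enumerate}
Then for all small $t>0$, the maps $f^\pm=f\pm tr$ form a Minkowski pair of analytic embeddings with Gauss map $N$ and non-congruent images.
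\end{proposition}

\begin{proof}
By Proposition~\ref{p-even}, only the non-congruence needs a proof. Suppose that isometries $g_t$ take $f^-(M)$ to $f^+(M)$ for a sequence $t\to0$. Each limit point of $g_t$ preserves $f(M)$, so $g_t\to\mathrm{id}$ by~(ii). The linear part of $g_t$ preserves $\Gamma$, because both surfaces have the Gauss map $N$. By~(iii), $g_t$ is a translation by some vector $c_t$ once $t$ is small.

Let $x_0$ maximize $|f|$. Then $K(x_0)>0$, so $N$ is a diffeomorphism near $x_0$, and $x_0$ is the only maximum point of $f\cdot N(x_0)$. For small $t$ and $x$ near $x_0$, each maximum point of $f^\pm\cdot N(x)$ is close to $x_0$ and has normal $N(x)$, so it equals $x$. Comparing the two maxima, we get $(2tr-c_t)\cdot N=0$ near $x_0$. Since $dr\cdot N=0$, differentiation gives $(2tr-c_t)\cdot dN=0$. Thus $2tr=c_t$ near $x_0$. By analyticity, $r$ is constant, contrary to~(i).
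\end{proof}

\section{Gluing and approximation of bending pairs}\label{sec-glue}

This section provides three general tools. They are stated in Section~\ref{ssec-tools} and proved in Section~\ref{ssec-tools-proof}.

\subsection{Statement of the results}\label{ssec-tools}
Let $F=(f,\tau)$, where $f$ is an immersion and $\tau$ is arbitrary. We use the metric induced by $f$, with its connection $\nabla$, and identify vectors with covectors. Symmetric $2$-tensors at a point form an oriented Euclidean $3$-space, so they have scalar and cross products. Let $\II$ be the second fundamental form. Put
\begin{gather*}
 b_{ij}=N\cdot\nabla_i\nabla_j\tau,\qquad J=\II\times b,\qquad a=|J|^2,\qquad \lambda=a\det J,\\
 \theta=(\adj J)(a\Div J-J\nabla a),\qquad \kappa\,dA=\lambda\,d\theta-d\lambda\wedge\theta,\\
 \Delta(F)=a\,(\kappa^2+\lambda^2|d\kappa|^2).
\end{gather*}
All these are analytic functions of a finite jet of $F$.

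\begin{definition}
The pair $F$ is \emph{regular} at a point if $\det J\neq0$ and $(\kappa,d\kappa)\ne(0,0)$ there.
\end{definition}

This is an open condition, and it implies $\Delta(F)>0$. The function $\kappa$ has the following meaning where $\det J\ne0$. Let $\sigma_0$ be any nowhere zero tensor field orthogonal to $\II$ and $b$, hence a multiple of $J$. At each point, the equation $\Div(e^m\sigma_0)=0$ is equivalent to $dm=\alpha$, where $\alpha=-\sigma_0^{-1}\Div\sigma_0$. This $1$-form differs from $-\theta/\lambda=-J^{-1}\Div J+da/a$ by an exact form. Therefore
\begin{equation}\label{eq-kappa}
 \kappa\,dA=-\lambda^2d\alpha .
\end{equation}

\begin{proposition}[Gluing]\label{p-glue}
Let $F$ be a bending pair that is regular on a compact annulus $W$. For each bending pair $F'$ on $W$ sufficiently close to $F$, there is a regular bending pair $F''$ on $W$ equal to $F$ near the first boundary circle and to $F'$ near the second one. Moreover, $F''\to F$ as $F'\to F$.
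\end{proposition}

\begin{proposition}[Positive curvature]\label{p-elliptic}
Let $B$ be a compact connected domain with nonempty smooth boundary in an analytic surface. Each bending pair on $B$ with $K>0$ is a limit, on compact subsets of the interior, of analytic bending pairs defined in the interior.
\end{proposition}

\begin{proposition}[Closed surfaces]\label{p-analytic}
Let $F$ be a bending pair on a closed analytic surface $M$. If $F$ is analytic near each zero of $\Delta(F)$, then $F$ is a limit of analytic bending pairs on $M$.
\end{proposition}

\subsection{Proof of the results}\label{ssec-tools-proof}
The linearization of $\D$ at $F$ is $L_F(\dot f,\dot\tau)=d\dot f\cdot d\tau+df\cdot d\dot\tau$. We first invert it up to the factor $\Delta$.

\begin{lemma}\label{l-inverse}
There is a linear differential operator $T_F$, whose coefficients are analytic functions of a finite jet of $F$, such that $L_FT_FE=\Delta(F)E$ for each symmetric tensor field $E$. Here $f$ is any immersion, and $\tau$ need not be a bending.
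\end{lemma}

\begin{proof}
The formal adjoint of $L_F$ is
\[
 L_F^*\sigma=-\big(\nabla_i(\sigma^{ij}\tau_j),\ \nabla_i(\sigma^{ij}f_j)\big).
\]
Write $X\equiv Y$ if $X-Y$ is obtained from $L_F^*\sigma$ by a linear differential operator with coefficients as in the lemma. Such congruences can be differentiated, and multiplied by such coefficients. We have
\[
 \nabla_i(\sigma^{ij}f_j)=(\Div\sigma)^jf_j+(\sigma\cdot\II)N,\qquad
 N\cdot\nabla_i(\sigma^{ij}\tau_j)=(\Div\sigma)^j\,N\cdot\tau_j+\sigma\cdot b .
\]
Hence $\Div\sigma\equiv0$ and $\sigma\cdot\II\equiv\sigma\cdot b\equiv0$. Thus $\sigma\times J=(\sigma\cdot b)\II-(\sigma\cdot\II)b\equiv0$. Taking the cross product with $J$ once more, we get
\[
 a\sigma\equiv\mu J,\qquad\text{where }\mu=\sigma\cdot J .
\]
Consequently,
\[
 0\equiv a^2\Div\sigma=a\Div(a\sigma)-a\sigma\nabla a\equiv aJ\nabla\mu+\mu(a\Div J-J\nabla a).
\]
Multiplication by $\adj J$ gives $\eta:=\lambda\,d\mu+\mu\theta\equiv0$. Then
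\[
 \kappa\mu\,dA=\lambda\,d\eta-(d\lambda-\theta)\wedge\eta\equiv0,\qquad
 \lambda\mu\,d\kappa=\lambda\,d(\kappa\mu)-\kappa\eta+\kappa\mu\theta\equiv0 .
\]
So $\Delta\sigma\equiv(\kappa^2+\lambda^2|d\kappa|^2)\mu J\equiv0$. This means that $\Delta\sigma=S_FL_F^*\sigma$ for an operator $S_F$ of the required kind. Pass to formal adjoints and set $T_F=S_F^*$.
\end{proof}

We use the following special case of the Nash--Gromov implicit function theorem, including its continuity and locality properties.

\begin{theorem}[{Gromov \cite[\S2.3.2, Main Theorem]{Gro}}]\label{th-gromov}
Let $\D$ be a smooth nonlinear differential operator on a manifold $V$, and let $\mathcal A$ be a set of sections defined by an open condition on finite jets. Suppose that at each $F\in\mathcal A$ the linearization of $\D$ has a right inverse that is a linear differential operator whose coefficients are smooth functions of a finite jet of $F$. Fix $F\in\mathcal A$, compact sets $C_1,C_2\subset V$, and a neighborhood $U$ of $C_2$. If $F_1-F$ and $E$ are sufficiently small and supported in $C_1$ and $C_2$ respectively, then there is $F_2\in\mathcal A$ with
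\[
 \D(F_2)=\D(F_1)+E,\qquad F_2=F_1\ \text{outside }U .
\]
Moreover, $F_2\to F$ as $F_1\to F$ and $E\to0$.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{p-glue}]
Let $V$ be the interior of $W$ and $\mathcal A$ the set of regular pairs. By Lemma~\ref{l-inverse}, $E\mapsto T_F(E/\Delta(F))$ is a right inverse of $L_F$. Take a cutoff $\chi$ compactly supported in $V$ and equal to $1$ near the middle circle, and put $F_1=F+\chi(F'-F)$. The tensor $\D(F_1)$ is small and supported in two bands, one in each half of $V$. Let $E=-\D(F_1)$ in the first half and $E=0$ in the second. Apply Theorem~\ref{th-gromov} with $U$ relatively compact in the open first half. On that half, $F_2$ is a bending pair equal to $F$ near the boundary circle and to $F'$ near the middle circle. Extend it by $F'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-elliptic}]
Write $\tau=df(\xi)+\nu N$ and view $\xi$ as a $1$-form. Then $\D(F)=\operatorname{sym}\nabla\xi-\nu\,\II$. So bendings correspond to the solutions of $P_f\xi=0$, where $P_f\xi$ is the class of $\operatorname{sym}\nabla\xi$ modulo $\II$. Since $\II$ is definite, $P_f$ is elliptic. In conformal coordinates for $\II$, it is a generalized Cauchy--Riemann operator $\bar\partial\xi+c_1\xi+c_2\bar\xi$; see \cite{Vek}.

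We claim that $P_f\colon H^1(B)\to L^2(B)$ is onto. Since $\partial B\ne\emptyset$, the bundle $T^*B$ is trivial, so $P_f$ extends to an operator of the same type on a closed connected surface containing $B$. The extension is Fredholm. Hence the range of $P_f$ on $B$ has finite codimension and is closed. An element orthogonal to the range, extended by zero, solves the adjoint equation on the closed surface. It vanishes on an open set, hence everywhere by Carleman's unique continuation theorem \cite{Vek}. This proves the claim.

Take analytic maps $f_n\to f$. Identify the target bundles of $P_{f_n}$ with a fixed complement of $\II$. Then $P_{f_n}\to P_f$ in norm, so for large $n$ they have uniformly bounded right inverses $Q_n$. The forms $\xi_n=\xi-Q_nP_{f_n}\xi$ satisfy $P_{f_n}\xi_n=0$ and tend to $\xi$ in $H^1$. By interior elliptic estimates, they converge smoothly on compact subsets of the interior. They are analytic there, because the condition $\operatorname{sym}\nabla\xi_n\parallel\II$ for $f_n$ is an elliptic system with analytic coefficients. The corresponding bendings are as required.
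\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-analytic}]
Let $Z=\{\Delta(F)=0\}$. By analyticity near $Z$, the interior of $Z$ is closed. If $Z=M$, there is nothing to prove, so assume that $Z$ has no interior. We run Newton's method with corrections vanishing to a high order on $Z$.

\emph{Step 1: division by $\Delta$.} Let $d$ bound the order of $T_F$ and the order of the jets on which $T_F$ and $\Delta$ depend. Put $n=d+3$ and $m=2n-2$, so that $m-1-d=n$.

We use Cartan's Theorems A and B for real-analytic manifolds \cite{Car,Gra}: a coherent analytic sheaf is generated by global sections and has no higher cohomology. Consider the ideal sheaf generated by $\Delta(F)$ near $Z$ and by $1$ off $Z$. It is generated by finitely many global analytic functions. Let $\ell$ be the sum of their squares. Then $\Delta(F)^2/\ell$ extends to a positive smooth function on $M$, analytic near $Z$. By Theorem B for the sheaf generated by $\ell^{m+1}$, there is an analytic map $G\colon M\to\R^6$ such that
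\[
 F=G+\ell^{m+1}H,
\]
where $H$ is smooth on $M$ and analytic near $Z$. Put $Y_*=\ell^{m+1-n}H$ and $F[Y]=G+\ell^nY$, so that $F=F[Y_*]$. Below, $Y$ ranges over maps whose $2d$-jets are close to those of $Y_*$. We record three facts.

(a) We have $\D(G+\ell^{m+1}H')=\ell^m\mathcal E(H')$, where $\mathcal E$ is analytic in the $1$-jet of $H'$, and $\mathcal E(H)=0$. Indeed, the left side is congruent to $\D(G)$ modulo $\ell^m$. The case $H'=H$ shows that $\D(G)/\ell^m$ is analytic.

(b) We have $\Delta(F[Y])^2=\ell\,U(Y)$, where $U$ is analytic in the $d$-jet of $Y$ and has no zeros. Indeed, near $Z$ the $d$-jets of $F[Y]$ and $F$ are congruent modulo $\ell$, so the quotient is analytic. It is positive for $Y=Y_*$.

(c) We have $\D(\ell^nX)=\ell^m\mathcal Q(X)$, where $\mathcal Q$ is a quadratic form in the $1$-jet of $X$ with analytic coefficients.

Now suppose that $\D(F[Y])=\ell^mE$, and set
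\begin{equation}\label{eq-newton}
 X=-\ell^{-n}\,T_{F[Y]}\big(\ell^{m-1}\Delta(F[Y])\,E/U(Y)\big).
\end{equation}
Since $m-1-d=n$, the negative power of $\ell$ cancels. So $X$ is obtained from $E$ by a linear differential operator of order at most $d$ with coefficients analytic in the $2d$-jet of $Y$. By Lemma~\ref{l-inverse} and~(b), $L_{F[Y]}(\ell^nX)=-\ell^mE$. As $\D$ is quadratic, (c) gives
\begin{equation}\label{eq-error}
 \D(F[Y+X])=\ell^m\mathcal Q(X).
\end{equation}

\emph{Step 2: the initial approximation.} Embed $M$ analytically in some $\R^k$ \cite{Gra}. Let $M_s$ be the $s$-neighborhood of $M$ in its complexification in $\C^k$. Norms are taken in a fixed finite atlas. We write $O(\delta^\infty)$ for a quantity that is $O(\delta^j)$ for each $j$ as $\delta\to0$.

Extend $H$ to a smooth compactly supported map on $\R^k$. Define $H_\delta$ by restricting its Fourier transform to the ball of radius $1/\delta$. The map $H_\delta$ is entire and real on $\R^k$, and there $H_\delta-H=O(\delta^\infty)$ with all derivatives. For each fixed $c$, each derivative of $H_\delta$ is bounded on $|\operatorname{Im}x|\le c\delta$ uniformly in $\delta$.

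Put $Y_0=\ell^{m+1-n}H_\delta$ and $E_0=\mathcal E(H_\delta)$. By~(a), $\D(F[Y_0])=\ell^mE_0$, and $E_0=O(\delta^\infty)$ on $M$ with all derivatives. Taylor's formula in the imaginary directions gives $\sup_{M_\delta}|E_0|=O(\delta^\infty)$. Also, the $2d$-jets of $Y_0$ on $M_\delta$ are $O(\delta)$-close to the compact set of $2d$-jets of $Y_*$. Fix a compact complex neighborhood $\mathcal N$ of this set on which the coefficients in~\eqref{eq-newton} are holomorphic.

\emph{Step 3: the iteration.} Define $X_j$ from $Y_j,E_j$ by~\eqref{eq-newton}, and put $Y_{j+1}=Y_j+X_j$ and $E_{j+1}=\mathcal Q(X_j)$. By~\eqref{eq-error}, $\D(F[Y_j])=\ell^mE_j$. Let $s_j=\delta(1+2^{-j})/2$ and $e_j=\sup_{M_{s_j}}|E_j|$. As long as the $2d$-jets of $Y_j$ on $M_{s_j}$ lie in $\mathcal N$, Cauchy's estimates give
\[
 \|X_j\|_{C^{2d}(M_{s_{j+1}})}\le C(2^j/\delta)^{3d}e_j,\qquad e_{j+1}\le C(2^j/\delta)^{6d}e_j^2,
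\]
with $C$ independent of $j$ and $\delta$. The numbers $a_j=C(2^{j+1}/\delta)^{6d}e_j$ bound the displayed norms of $X_j$ and satisfy $a_{j+1}\le a_j^2$ and $a_0=O(\delta^\infty)$. Hence for small $\delta$ the jets never leave $\mathcal N$, and $Y_j$ converges uniformly on $M_{\delta/2}$ to a holomorphic map $Y=Y_0+O(\delta^\infty)$, real on $M$. Thus $F[Y]$ is an analytic bending pair. By Cauchy's estimates, it tends to $F$ smoothly as $\delta\to0$.
\end{proof}

\section{Analytic bending pairs of arbitrary genus}\label{sec-genus}

We state the existence theorem in Section~\ref{ssec-existence}, study the building blocks in Section~\ref{ssec-blocks}, and assemble them in Section~\ref{ssec-assembly}.

\subsection{Statement of the existence theorem}\label{ssec-existence}

\begin{theorem}\label{th-bending}
For each $g\ge0$, there is an analytic bending pair on a closed surface of genus $g$ that satisfies conditions \textup{(i)--(iii)} of Proposition~\ref{p-reduction} and whose Gauss map has only folds.
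\end{theorem}

\subsection{Geometric properties of necks and spheres}\label{ssec-blocks}

\subsubsection{The neck}
Put
\[
 \rho_0=(1+z^2)^{1/4},\qquad\psi_0=z(1+z^2)^{-5/4}.
\]
Then
\[
 \frac{\rho_0''}{\rho_0}=\frac{2-z^2}{4(1+z^2)^2},\qquad \psi_0''=-\frac{15(2-z^2)}{4(1+z^2)^2}\,\psi_0 ,
\]
so~\eqref{eq-ode} holds with $k=4$. The resulting analytic bending pair $F_0=(f_0,\tau_0)$ is called the \emph{neck}. Its curvature is positive for $|z|>\sqrt2$ and negative for $|z|<\sqrt2$. The reflection in the plane $z=0$ preserves the surface and takes $\tau_0$ to $-\tau_0$.

To check regularity, we use the following description. Let $A_\eps=\operatorname{diag}(\eps,\eps,\eps^2)$.

\begin{lemma}\label{l-graph}
Let $(f,\tau)$ be a bending pair, where $f$ is the graph of $z(x,y)$, and let $\zeta$ be the vertical component of $\tau$. Then $\II=N_3\Hess z$ and $b=N_3\Hess\zeta$. A tensor $\sigma^{ij}$ orthogonal to $\II$ has zero divergence at a point if and only if $\sigma^{ij}/N_3$ has zero divergence in the Euclidean $xy$-plane at that point. In particular, the image under $A_\eps$ of a regular pair of this form is regular.
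\end{lemma}

\begin{proof}
From $\tau_i=r\times f_i$ we get $\nabla_j\nabla_i\tau=r_j\times f_i+\II_{ij}\,r\times N$. The first term is normal by Proposition~\ref{p-even}, so it equals $b_{ij}N$. Thus $\tau_{ij}=b_{ij}N+r\times f_{ij}$. Since $f_{ij}=(0,0,z_{ij})$, we get $\zeta_{ij}=N_3b_{ij}$ and $\II_{ij}=N_3z_{ij}$. Thus, precisely, $b=N_3^{-1}\Hess\zeta$; the identity for $b$ in the statement is meant, and used, only up to this nonzero scalar factor.

If $\sigma\cdot\II=0$, then $\nabla_i(\sigma^{ij}f_j)=(\Div\sigma)^jf_j$. The horizontal components of the left side are $N_3\,\partial_i(\sigma^{ij}/N_3)$, which proves the second assertion. Finally, $A_\eps$ only multiplies $(x,y)$, $z$, and $\zeta$ by constants. So it preserves the line spanned by $J$ and the form $d\alpha$ in~\eqref{eq-kappa}.
\end{proof}

\begin{lemma}\label{l-regular}
There is $z_0>2$ such that the neck is regular for $|z|\ge z_0$.
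\end{lemma}

\begin{proof}
By symmetry, take $z$ large and positive. In polar coordinates $(\rho,\varphi)$, the neck is the graph of $z=\sqrt{\rho^4-1}$, and~\eqref{eq-mode} gives $\zeta=\frac14(6\rho^{-4}-5\rho^{-8})\cos4\varphi$. In this proof, $t=\rho^{-4}$, $s=\sin4\varphi$, $c=\cos4\varphi$, and a dot means $\rho\,\partial_\rho=-4t\,\partial_t$. In the orthonormal polar frame, $\Hess z$ and $\Hess\zeta$ are nonzero multiples of
\[
 \begin{pmatrix}1-3t&0\\0&1-t\end{pmatrix}\qquad\text{and}\qquad
 \begin{pmatrix}2(1-3t)c&(2-3t)s\\(2-3t)s&-2(1-t)c\end{pmatrix}.
\]
These are linearly independent. The tensors orthogonal to both are the multiples of
\[
 \sigma_0=\begin{pmatrix}s&pc\\pc&-qs\end{pmatrix},\qquad p=-\frac{2-6t}{2-3t},\qquad q=\frac{1-3t}{1-t}.
\]
Since $D:=-\det\sigma_0=qs^2+p^2c^2>0$, we have $\det J\ne0$. The planar divergence of $e^m\sigma_0$ vanishes if and only if
\[
 s\dot m+pc\,m_\varphi=s(4p-1-q),\qquad pc\,\dot m-qs\,m_\varphi=c(4q-2p-\dot p).
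\]
Solving for $\dot m$ and $m_\varphi$, we get $dm=\alpha$, where
\[
 \alpha=\Big(4p-1-q-\frac{\gamma pc^2}{D}\Big)\frac{d\rho}{\rho}+\frac{\gamma sc}{D}\,d\varphi,\qquad
 \gamma=4p^2+(1-q)p-4q+\dot p .
\]
We have $p=-1+\frac32t+O(t^2)$ and $q=1-2t+O(t^2)$, hence $\gamma=-12t+O(t^2)$. Using $(c^2/D)_\varphi=-8qsc/D^2$, we obtain
\[
 d\alpha=\frac{sc}{D^2}\big(\dot\gamma D-\gamma\dot D-8\gamma pq\big)\frac{d\rho}\rho\wedge d\varphi
 =sc\,\big(-48t+O(t^2)\big)\frac{d\rho}\rho\wedge d\varphi .
\]
By Lemma~\ref{l-graph} and~\eqref{eq-kappa}, for small $t$ the function $\kappa$ is $\sin8\varphi$ times a nowhere zero function. So $\kappa$ and $d\kappa$ have no common zeros.
\end{proof}

Next we make an end of the neck exactly paraboloidal. Fix a smooth $\chi\ge0$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $R>z_0+2$ and $z\ge1$, put
\[
 \rho_R=\big(z^2+\chi(z/R)\big)^{1/4}.
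\]
Let $\psi_R$ be the solution of~\eqref{eq-ode} with $\rho=\rho_R$ and $k=4$ that equals $z^{-3/2}$ for $z\ge2R$. We get a bending pair $F_R=(f_R,\tau_R)$. For $z\ge2R$, it is the paraboloid with the field $\tau_\infty$.

\begin{lemma}\label{l-truncation}
As $R\to\infty$, we have $F_R\to F_0$ on $1\le z\le z_0+2$. For large $R$, the surface $f_R$ has positive curvature for $z\ge2$.
\end{lemma}

\begin{proof}
For $y\in[1,2]$, we have $R^{-1/2}\rho_R(Ry)=\sqrt y+O(R^{-2})$ in $C^2$. Thus $\rho_R''<0$ on $[R,2R]$, and the second assertion follows. By~\eqref{eq-ode}, we also get $R^{3/2}\psi_R(Ry)=y^{-3/2}+O(R^{-2})$ in $C^1$, and the same holds for $\psi_0$. So at $z=R$ the difference $\psi_R-\psi_0$ is $O(R^{-7/2})$ and its derivative is $O(R^{-9/2})$.

On $[1,R]$, this difference is a linear combination of $\psi_0$ and the second solution $\psi_1=\psi_0\int_1^z\psi_0^{-2}$. Here $\psi_1=O(z^{5/2})$, $\psi_1'=O(z^{3/2})$, and the Wronskian of $\psi_0,\psi_1$ is $1$. Taking Wronskians at $z=R$, we find that the two coefficients are $O(R^{-2})$ and $O(R^{-6})$.
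\end{proof}

\begin{lemma}\label{l-extension}
Fix $R$ and a function $h$ holomorphic near $0$. For small $\eps>0$, the bending $\tau[\eps^3h(\eps w)]$ of the zone $2R\le z\le3R$ of the paraboloid extends to a bending $\beta_\eps$ of $f_R$ on $1\le z\le3R$. Moreover, $\beta_\eps\to0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Write $h=\sum a_nw^n$ with $|a_n|\le C^{n+1}$. The given field is $\sum\eps^{n+3}\tau[a_nw^n]$. The terms with $n\le2$ extend as trivial bendings. By Example~\ref{ex-paraboloid}, each other term is extended by solving~\eqref{eq-ode} with $\rho=\rho_R$ and $k=n-1$. The vector $v=(k\psi,\psi')$ satisfies $|v'|\le C'k|v|$. By Gronwall's inequality and~\eqref{eq-ode}, the extension of $\tau[a_nw^n]$ has $C^l$ norm at most $C_l\,n^{l+1}C_*^n$, where $C_*$ is independent of $l$ and $n$. So for $\eps<1/(2C_*)$ the series converges in each $C^l$, and its sum is $O(\eps^3)$.
\end{proof}

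\subsubsection{The sphere}
The map $\Pi(x)=x/(1+x_3)$ takes the paraboloid onto the sphere $|x|^2=x_3$ of diameter $1$, without its top point $(0,0,1)$.

\begin{lemma}\label{l-pole}
The image of $\tau_\infty$ under $\Pi$ extends analytically to the top point. Thus it is a bending of the sphere with the origin removed.
\end{lemma}

\begin{proof}
Use the coordinate $v=1/w$ at the top point. By Lemma~\ref{l-projective}, the image is
\[
 \frac{|v|^2\tau_\infty+|v|^2(\tau_\infty\cdot f)e_3}{1+|v|^2}.
\]
Here $|v|^2\tau_\infty=(-|v|^2v^3-3\bar v\Re v^4,\ \tfrac32|v|^2\Re v^4)$ and $|v|^2\,\tau_\infty\cdot f=-\tfrac52\Re v^4$ are polynomials.
\end{proof}

We call this field the \emph{pole field} at the origin.

\subsection{Proof of the existence theorem}\label{ssec-assembly}

\begin{proof}[Proof of Theorem~\ref{th-bending}]
\emph{Step 1: touching spheres.} Let $\Lambda\subset\mathbb Z^3$ consist of the ladder $\{0,\dots,g\}\times\{0,1\}\times\{0\}$ and the three tails $\{-je_i:1\le j\le g+1+i\}$, $i=1,2,3$. Place a sphere of diameter $1$ at each point of $\Lambda$. The graph of contacts is connected and has $g$ independent cycles. The union of the spheres has no nontrivial symmetry. Indeed, only the sphere centered at $0$ has more than three contacts, and the tails are distinguished from each other and from the ladder by their lengths.

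At each contact point, choose Cartesian coordinates in which the two spheres are $|x|^2=\pm x_3$. Put the pole field on the upper sphere and minus its mirror image on the lower one. On each sphere, add the fields coming from all its contact points and multiply the sum by $\eps^2$. We get a bending of the sphere with these points removed. From now on, we describe only the upper side of a contact. The lower side is treated by reflection and a change of sign of the field.

\emph{Step 2: the beads.} By Lemma~\ref{l-pole} and Example~\ref{ex-paraboloid}, near a contact point our bending is the image under $\Pi$ of $\eps^2(\tau_\infty+\tau[h])$, where $h$ is holomorphic near $0$ and independent of $\eps$. The map $A_\eps$ preserves the paraboloid, and the image of $\tau[h]$ under $A_\eps^{-1}$ is $\tau[\eps h(\eps w)]$. In particular, that of $\tau_\infty$ is $\eps^{-2}\tau_\infty$. So our bending is the image under $\Pi A_\eps$ of
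\[
 \tau_\infty+\tau[\eps^3h(\eps w)].
\]
Remove from the sphere the cap corresponding to $z<3R$. In its place, insert the image under $\Pi A_\eps$ of the pair $(f_R,\tau_R+\beta_\eps)$, $2\le z\le3R$, given by Lemma~\ref{l-extension}. The old and new pairs agree for $2R\le z\le3R$. Doing this at all contact points, we turn each sphere into a compact surface with boundary, carrying a smooth bending pair. We call it a \emph{bead}.

Take $R$ large and then $\eps$ small. Each inserted collar is within $O(\eps)$ of its contact point, and its heights $x_3$ are positive and below those of the remaining part of the sphere. So the beads are embedded and disjoint. They have $K>0$ by Lemma~\ref{l-truncation}, because projective maps preserve the sign of $K$.

By \emph{model coordinates} at a contact we mean the image under $A_\eps^{-1}$. In these coordinates, the collar is the image of $(f_R,\tau_R+\beta_\eps)$ under $x\mapsto x/(1+\eps^2x_3)$. By Lemmas~\ref{l-truncation} and~\ref{l-extension}, on $2\le z\le z_0+2$ it is as close to $F_0$ as we wish.

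The coordinates $(z,\varphi)$ on the collars and the usual charts on the round parts give each bead an analytic structure. By Proposition~\ref{p-elliptic}, we replace the pair on each bead by an analytic one. We discard the parts $z<z_0$ of the collars. On the rest, the new pair can be taken arbitrarily close to the old one, with $R$ and $\eps$ fixed.

\emph{Step 3: gluing.} At each contact, take the image under $A_\eps$ of the neck $F_0$, $|z|\le z_0+1$. Identify its annuli $z_0\le|z|\le z_0+1$ with the corresponding annuli of the two beads. We get a closed analytic surface $M$ of genus $g$.

On each of these annuli, apply Proposition~\ref{p-glue} in model coordinates, with $F=F_0$ and $F'$ coming from the bead. This is possible by Lemma~\ref{l-regular} and Step~2, because the required closeness depends only on $F_0$ and $z_0$. The result is a smooth bending pair $(f,\tau)$ on $M$. It is analytic outside the annuli. On the annuli, it is regular in model coordinates, hence also in the original ones by Lemma~\ref{l-graph}.

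\emph{Step 4: the shape.} In model coordinates, each cylinder $|z|\le z_0+2$ is close to $f_0$. So it is embedded, and $K>0$ on the gluing annuli. The complement of all the cylinders $|z|<z_0+1$ is embedded as a small perturbation of a part of the beads. A cylinder $|z|\le z_0+1$ does not meet the complement of the cylinder $|z|\le z_0+2$ containing it, because each point of that complement either has a different height or is far from the contact point. Thus $f$ is an embedding.

The curvature vanishes only on the circles $z=\pm\sqrt2$ of the necks. Near them, $f$ is a surface of revolution whose meridian has a simple inflection and whose other principal curvature is nonzero. So $N$ has only folds. Along these circles, $N$ is proportional to $(\eps e^{i\varphi},-\rho_0'(\pm\sqrt2))$. Since the contacts occur in all three coordinate directions, $\Gamma$ is Hausdorff close to $\{\pm e_1,\pm e_2,\pm e_3\}$. Also, $f(M)$ is Hausdorff close to the union of the spheres, and $\tau$ is nontrivial because $\tau_0$ is.

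\emph{Step 5: analyticity.} By Step~3 and Proposition~\ref{p-analytic}, we may replace $(f,\tau)$ by an arbitrarily close analytic bending pair. Embeddedness, nontriviality, the fold condition, and both Hausdorff estimates persist. In particular, (i) holds.

Since the union of the spheres has no symmetry, for small $\eps$ the symmetry group of $f(M)$ lies in any prescribed neighborhood of the identity. A Lie group has no small subgroups, so~(ii) follows. Finally, an infinite closed subgroup of $O(3)$ contains all the rotations about some axis. A set close to $\{\pm e_1,\pm e_2,\pm e_3\}$ cannot be invariant under them, which gives~(iii).
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{th-main}]
Apply Proposition~\ref{p-reduction} to the pair given by Theorem~\ref{th-bending}. The surfaces $f^\pm$ have the same Gauss map as $f$, and their curvature is a positive multiple of that of $f$. So the Gauss map still has only folds.
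\end{proof}

\section{Smooth Minkowski pairs}\label{sec-smooth}

Without analyticity, the sign in~\eqref{eq-even} can be chosen independently in different places, as is done for isometric surfaces in \cite{GQRZ}. Recall that a closed surface is \emph{tight} if $\int_{K>0}K\,dA=4\pi$. We use the following result \cite[Theorem~1.1, its proof, and Proposition~2.1]{GQRZ}. For each $g\ge1$, there is a smooth tight embedding $f$ of genus $g$, with $0$ a regular value of $K$, having nonzero bendings $\tau_1,\tau_2,\dots$ whose supports are pairwise disjoint and lie in a compact subset of $\{K<0\}$.

\begin{proposition}
For each $g\ge1$, there is a continuum of smooth tight embeddings of genus $g$ with the same vector area and pairwise non-congruent images, such that $0$ is a regular value of their curvature.
\end{proposition}

\begin{proof}
Take $f$ and $\tau_j$ as above. The convex hull of $f(M)$ is not an ellipsoid, because $f(M)$ contains all its extreme points and $g\ge1$. So the compact group of its affine symmetries has dimension at most $1$. After a linear map (Lemma~\ref{l-projective}), only finitely many of these symmetries are isometries.

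The rotation fields $r_j$ are nonzero and have disjoint supports. Choose $t_j>0$ small and decreasing fast enough, and put
\[
 f_s=f+\sum_j s_jt_jr_j,\qquad s\in\{-1,1\}^{\mathbb N}.
\]
These are smooth embeddings. By Proposition~\ref{p-even}, they have a common vector area and the same Gauss map $N$ as $f$. They coincide with $f$ near $\{K\ge0\}$, so they are tight, have the same convex hull, and have $0$ as a regular value of the curvature.

If $f_s(M)=f_{s'}(M)$, then $f_{s'}=f_s\circ\phi$ for a map $\phi$ uniformly close to the identity, and $N\circ\phi=N$. Since $N$ is a local diffeomorphism on $\{K<0\}$, the map $\phi$ is the identity on the supports, and $s=s'$. So the images are distinct. A congruence between two of them preserves the convex hull. Hence each congruence class contains only finitely many of them.
\end{proof}

\section{Conclusion and future work}\label{sec-final}

The orthogonality of a surface and its dual, which produces deformable nets in \cite{PPS}, also produces closed surfaces with equal Minkowski data. Combined with the gluing of bending pairs, it shows that neither analyticity nor the fold condition restores uniqueness in any genus. An analytic closed surface has no flat places, so the examples asked for in \cite{KM} exist as well.

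\subsection{Future research}
Our analytic surfaces come in pairs. We do not know whether three or more embedded analytic surfaces can share their Minkowski data, or whether there is a continuous family of them, which would be the closed counterpart of a deformable net. Our construction also relies on a special neck, and it leaves open whether the data determine a \emph{generic} closed surface. Finally, the vector area of a hypersurface in $\R^n$ has degree $n-1$, so identity~\eqref{eq-even} needs a replacement for $n\ge4$.

\end{document}
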